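\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

\def\Ex{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\er{{\mathbb R}}
\def\ve{\varepsilon}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\sm{{\mathsf m}}

\title[The limit of operator $\ell_p\to\ell_q$ norms]{The limit of operator $\ell_p\to\ell_q$ norms of random matrices with iid entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an $m\times n$ matrix with iid centered entries of variance one, and let $m/n\to\alpha\in(0,\infty)$. For every $(p,q)\neq(1,\infty)$ we find the limit of $n^{-\kappa}\|X\|_{\ell_p^n\to\ell_q^m}$, where $\kappa=\kappa(p,q)$ is explicit. We show that convergence holds if and only if $t^{2/\kappa}\Pr(|X_{1,1}|>t)\to0$. The limit is universal for $q<2<p$, and in general it is not universal elsewhere, even on the lines $p=2$ and $q=2$. The proof includes an asymptotically exact form of Chevet's inequality for iid matrices and arbitrary permutation invariant sets.
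\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $X=(X_{i,j})_{i\le m,j\le n}$ be a matrix whose entries are independent copies of a fixed random variable $X_1$ with $\Ex X_1=0$ and $\Ex X_1^2=1$. If $m/n\to\alpha$ and $\Ex X_1^4<\infty$, then the spectral norm of $X/\sqrt n$ tends to $1+\sqrt\alpha$ \cite{YBK}. Convergence in probability holds exactly when $t^4\Pr(|X_1|>t)\to0$ \cite{Sil}. Our aim is to prove the corresponding theorem for the norms
\[
\|X\|_{p\to q}=\sup_{t\in B_p^n}\|Xt\|_q,\qquad 1\le p,q\le\infty .
\]
We write $p^*$ for the conjugate exponent, $|x|$ for the Euclidean norm, and $X_1,X_2,\dots$ for independent copies of $X_1$. The letters $g$ and $G$ stand for a standard Gaussian vector and matrix. Unless we say otherwise, $n\to\infty$ and $m/n\to\alpha\in(0,\infty)$.

Seginer \cite{Seg} found the order of the expected spectral norm. Lata{\l}a and Strzelecka \cite{LS} found the order of $\Ex\|X\|_{p\to q}$ for all $p,q$, provided that $\|X_1\|_{2\rho}\le C\|X_1\|_\rho$ for all $\rho\ge1$. For fixed $p^*,q<\infty$ it is $A+B$, where
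\begin{equation}\label{eq:AB}
A=m^{1/q}\sup_{t\in B_p^n}\Bigl\|\sum_jt_jX_j\Bigr\|_q,\qquad
B=n^{1/p^*}\sup_{s\in B_{q^*}^m}\Bigl\|\sum_is_iX_i\Bigr\|_{p^*}.
\end{equation}
For proportional $m$ and $n$ this is of order $n^\kappa$, with
\[
\kappa=\frac1{p^*\wedge q}+\Bigl(\frac1{p^*\vee q}-\frac12\Bigr)_+ .
\]
Exact asymptotics have been studied for matrices with nonnegative entries \cite{DMR} and for L\'evy matrices \cite{RX}. Chen and Sen \cite{CS} treated Gaussian quadratic forms on $B_p^n$, and noted that Chevet's inequality \cite{Ch} gives the Gaussian constant for some $p,q$. Related results on spin glasses are discussed after our theorems.

Two kinds of constants will appear. The first is
\[
a_{p,q}=\sup\Bigl\{\Bigl\|\sum_jt_jX_j\Bigr\|_q\colon t\text{ finitely supported},\ \|t\|_p\le1\Bigr\}.
\]
The second is a variational quantity of Parisi type. A \emph{path} is a function $\eta$ on $[0,\infty)$ which equals $\eta_k$ on $[\zeta_k,\zeta_{k+1})$, where $0=\zeta_0<\dots<\zeta_K<\zeta_{K+1}=\infty$ and $0\le\eta_0\le\dots\le\eta_K$. Let $\cP(v)$ be the set of paths with last value $v$. For a Lipschitz function $f$ put $f_K=f$ and
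\begin{equation}\label{eq:rec}
f_{k-1}(z)=\zeta_k^{-1}\log\Ex\exp\bigl(\zeta_kf_k(z+\sqrt{\eta_k-\eta_{k-1}}\,g)\bigr),\qquad \cE_\eta f=\Ex f_0(\sqrt{\eta_0}\,g).
\end{equation}
For a law $\nu$ with finite support $\mathsf A\subset\er$ let
\[
\Phi_\nu(\eta)=\inf_{b\in\er^{\mathsf A}}\Bigl\{\cE_\eta\bigl[z\mapsto\max_{a\in\mathsf A}(az+b_a)\bigr]-\sum_a\nu(a)b_a\Bigr\}.
\]
For simple random variables $\sigma,c$ let $\Phi_{\sigma|c}=\sum_i\Pr(c=i)\Phi_{\mathrm{Law}(\sigma|c=i)}$. Given two such pairs $(\sigma,c)$ and $(\tau,d)$, put $u=\Ex\sigma^2$, $v=\alpha\Ex\tau^2$, and
\begin{equation}\label{eq:Gamma}
\Gamma(\sigma|c,\tau|d)=\inf_{\xi\in\cP(u)}\sup_{\eta\in\cP(v)}\bigl\{\Phi_{\sigma|c}(\eta)+\alpha\Phi_{\tau|d}(\xi)-\Theta(\xi,\eta)\bigr\},\quad
\Theta(\xi,\eta)=\frac12\int_0^\infty(uv-\xi\eta).
\end{equation}
If $c,d$ are constant, $\sigma\sim\nu$ and $\tau\sim\mu$, we write $\Gamma(\nu,\mu)$. Finally, for finitely supported laws $\nu,\mu$ and $h,h'\in L_2$ let
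\[
\cG(\nu,\mu;h,h')=\sup\{\Ex\sigma h+\alpha\Ex\tau h'+\Gamma(\sigma|c,\tau|d)\}.
\]
Here $c$ ranges over simple functions of $h$, and $\sigma\sim\nu$ is conditionally independent of $h$ given $c$. The variables $d$ and $\tau\sim\mu$ are related to $h'$ in the same way. In particular, $\cG(\nu,\mu;0,0)=\Gamma(\nu,\mu)$. We write $\|\nu\|_p$ for the $L_p$-norm of a variable with law $\nu$.

Our main result reads as follows. It omits only $\|X\|_{1\to\infty}=\max|X_{i,j}|$.

\begin{thm}\label{thm:main}
Let $p,q\in[1,\infty]$ and $(p,q)\ne(1,\infty)$. The following are equivalent:
\begin{enumerate}
\item[(a)] $t^{2/\kappa}\Pr(|X_1|>t)\to0$ as $t\to\infty$;
\item[(b)] $n^{-\kappa}\|X\|_{p\to q}$ converges in probability to a finite constant;
\item[(c)] $n^{-\kappa}\|X\|_{p\to q}$ converges in $L_1$ to the finite constant $\lambda_{p,q}$ defined below.
\end{enumerate}
If $p^*\vee q>2$, then
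\[
\lambda_{p,q}=\begin{cases}\alpha^{1/q}a_{p,q},&q<p^*,\\ (\alpha\vee1)^{1/q}a_{p,q},&q=p^*,\\ a_{q^*,p^*},&q>p^*.\end{cases}
\]
If $p^*,q\le2$, then
\begin{equation}\label{eq:lambda}
\lambda_{p,q}=\alpha^{-1/q^*}\sup\cG\Bigl(\nu,\mu;\sqrt\alpha\sum_is_iX_i,\sum_jt_jX_j\Bigr).
\end{equation}
The supremum runs over finitely supported laws $\nu,\mu$ and sequences $t,s$ such that $\|\nu\|_p^2+|t|^2\le1$ and $\|\mu\|_{q^*}^2+|s|^2\le1$, with $t=0$ unless $p=2$ and $s=0$ unless $q=2$.
\end{thm}

Thus the largest entry is the only obstruction to convergence. If $\kappa\ge1$, then (a) always holds. For $p^*,q<2$ the limit equals $\alpha^{-1/q^*}\sup\{\Gamma(\nu,\mu)\colon\|\nu\|_p,\|\mu\|_{q^*}\le1\}$, so it does not depend on the law of the entries.

Formula \eqref{eq:lambda} comes from a theorem that does not involve $\ell_p$ balls. Let $\cL(x)$ be the empirical law of the coordinates of $x$, and let $x^\pi$ be $x$ with its coordinates permuted by $\pi$. For $M\ge1$ write $x=x'+x''$, where $x'_j=x_jI_{\{|x_j|>M\}}$. For $x\in\er^n$ and $y\in\er^m$ put
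\[
\cG_M(x,y)=\cG\Bigl(\cL(x''),\cL(y'');\ n^{-1/2}\sum_iy_i'X_i,\ n^{-1/2}\sum_jx_j'X_j\Bigr).
\]

\begin{thm}\label{thm:chevet}
If $t^4\Pr(|X_1|>t)\to0$, then
\[
\lim_{M\to\infty}\limsup_{n\to\infty}\ \Ex\sup_{|x|^2\le n,\ |y|^2\le m}\Bigl|n^{-3/2}\max_{\pi,\pi'}\langle Xx^\pi,y^{\pi'}\rangle-\cG_M(x,y)\Bigr|=0 .
\]
\end{thm}

Consequently, $n^{-3/2}\sup_{x\in T,y\in S}\langle Xx,y\rangle$ is approximated by $\sup_{T\times S}\cG_M$, simultaneously for all permutation invariant sets $T\subset\sqrt nB_2^n$ and $S\subset\sqrt mB_2^m$. This determines, up to a factor $1+o(1)$, the norm of $X$ from any space with a $1$-symmetric basis into $\ell_q^m$, $q\le2$.

For $p^*,q>2$ we need no relation between $m$ and $n$. There the formula of \cite{LS} becomes exact when the sum is replaced by a maximum.

\begin{thm}\label{thm:shapes}
Let $2<p^*,q<\infty$, let all moments of $X_1$ be finite, and let $A,B$ be given by \eqref{eq:AB}. Then $\|X\|_{p\to q}/(A\vee B)\to1$ in $L_1$ as $m+n\to\infty$.
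\end{thm}

When both vectors are delocalized, our problem is the ground state problem for a bipartite spin glass. The free energy of such nonconvex models was identified recently. Chen, Issa and Mourrat \cite{CIM} did it for centered Ising spins (see also \cite{Ho}), and Boursier and Mourrat \cite{BM} allowed external fields by fixing the magnetization. Chen, Ho and Issa \cite{CHI} treated general spins by fixing their empirical distribution. The pair $(p,q)=(2,1)$ corresponds to the Hopfield model \cite{ABC,CCM}, and $p\in\{2,\infty\}$ is related to the perceptron \cite{CM,OA}.

We claim no priority for the Gaussian input of our proofs, Lemma~\ref{lem:conc} and Proposition~\ref{prop:gauss}. It belongs to this line of work, and for Gaussian entries with $p^*,q<2$ the existence of the limit can also be derived from \cite{CHI}. We give a direct proof because we need the explicit form \eqref{eq:Gamma}. Closing the cavity bound by concavity is the idea of \cite{CIM}. The contribution of this article is Theorems~\ref{thm:main}--\ref{thm:shapes}: they cover all exponents, describe the nonuniversal effect of localized vectors, and give the exact condition on the tails.

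Section~\ref{s:Phi} establishes the properties of $\Phi_\nu$, and Section~\ref{s:ex} contains examples. Gaussian matrices are treated in Section~\ref{s:gauss}. Section~\ref{s:trunc} reduces Theorems~\ref{thm:main} and~\ref{thm:chevet} to bounded entries. Theorem~\ref{thm:chevet} is proved in Section~\ref{s:perm}, and Theorems~\ref{thm:main} and~\ref{thm:shapes} in Section~\ref{s:norms}.

\section{Properties of the functionals $\Phi_\nu$}\label{s:Phi}

For $\beta>0$ let $\cP_\beta(v)$ consist of the paths equal to $v$ on $[\beta,\infty)$. Define $\Phi^\beta_\nu$ as $\Phi_\nu$, with the maximum replaced by $\beta^{-1}\log\sum_ae^{\beta(az+b_a)}$. Then
\begin{equation}\label{eq:beta}
0\le\Phi_\nu^\beta-\Phi_\nu\le\beta^{-1}\log|\mathsf A|.
\end{equation}
Rescaling $a$ and $\zeta$ reduces $\beta$ to $1$, and we write $\Psi_\nu=\Phi^1_\nu$. For $\eta\in\cP_1(v)$ we number the levels so that $\zeta_{K+1}=1$ and $\eta_{K+1}=v$, and we start \eqref{eq:rec} from $f_{K+1}=f$.

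Let $\cS\subset\er^L$ be finite and $f(z)=\log\sum_{x\in\cS}e^{\langle x,z\rangle+b_x}$. The recursion defines a Markov chain $Z^0,\dots,Z^K,\sigma$:
\begin{itemize}
\item $Z^0\sim\mathcal N(0,\eta_0)$;
\item $Z^k$ has density $\exp(\zeta_k(f_k(Z^k)-f_{k-1}(Z^{k-1})))$ with respect to $\mathcal N(Z^{k-1},\eta_k-\eta_{k-1})$;
\item $\sigma=x$ with probability proportional to $\exp(\langle x,Z^K\rangle+b_x+(v-\eta_K)|x|^2/2)$.
\end{itemize}
Its \emph{overlap path} equals $L^{-1}\Ex|\Ex(\sigma|Z^k)|^2$ on $[\zeta_k,\zeta_{k+1})$ and $L^{-1}\Ex|\sigma|^2$ on $[1,\infty)$. For $b=0$ we denote $\cE_\eta f$, the law of the chain and its overlap path by $\Psi_\cS(\eta)$, $Q_\cS$ and $\Xi_\cS(\eta)$. For $\cS=\mathsf A$ and $b$ optimal in $\Psi_\nu(\eta)$ we write $Q_\nu$ and $\Xi_\nu(\eta)$.

\begin{lem}\label{lem:conc}
The infimum defining $\Psi_\nu(\eta)$ is attained, and $\sigma\sim\nu$ under $Q_\nu$. For $\eta,\eta'\in\cP_1(v)$,
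\begin{equation}\label{eq:tangent}
\Psi_\nu(\eta')\le\Psi_\nu(\eta)-\frac12\int_0^1\Xi_\nu(\eta)\,(\eta'-\eta).
\end{equation}
\end{lem}

\begin{proof}
If $|\mathsf A|=1$, then $\Psi_\nu$ is affine and the claim is clear. Let $|\mathsf A|\ge2$. We use common levels for $\eta$ and $\eta'$, and put $d_k=\zeta_{k+1}-\zeta_k$ and $\zeta(t)=\sum_{k\le K}d_kI_{\{t\ge\eta_k\}}$. Define
\[
\phi(t,z)=\log\sum_ae^{az+a^2(v-t)/2+b_a}\quad(t\ge\eta_K),\qquad \phi_t+\tfrac12(\phi_{zz}+\zeta\phi_z^2)=0\quad(t>0).
\]
Then $\phi(\eta_k,\cdot)=f_k$ and $\phi(0,0)=\cE_\eta f$. Let $dZ_t=\zeta\phi_z\,dt+dW_t$ with $Z_0=0$. The variables $Z_{\eta_k}$ form the chain above. After time $\eta_K$ the process is a Brownian motion with random drift $\sigma$, and $\sm_t=\phi_z(t,Z_t)=\Ex(\sigma|Z_t)$ is a bounded martingale. Differentiating the recursion gives
\[
\partial_{b_a}\phi(0,0)=\Pr(\sigma=a),\qquad\partial_{\eta_k}\phi(0,0)=-\tfrac12d_k\xi_k,\quad\text{where }\xi_k=\Ex\sm_{\eta_k}^2 .
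\]
The Hessian in $b$ dominates the form $b'\mapsto\Ex\operatorname{Var}(b'_\sigma|Z^K)$, and $\phi(0,0)\ge\max b_a$. So, modulo constants, the minimizer $b$ is unique and bounded, and it makes $\sigma\sim\nu$. It is continuous in $\eta$, and smooth on $\{0<\eta_0<\dots<\eta_K\}$.

By continuity it suffices to prove concavity on this open set. Replace $\eta_k$ by $\eta_k+\ve\delta_k$, keep $b$ optimal, and denote $\partial_\ve$ at $\ve=0$ by a dot. We must show that
\begin{equation}\label{eq:goal}
\sum_kd_k\delta_k\dot\xi_k\ge0 .
\end{equation}

\textbf{Step 1: notation and regularity.} Let $\chi=\phi_{zz}>0$, and let $\rho(t,\cdot)$ and $\gamma_t$ be the densities of $Z_t$ and $W_t$. By Girsanov's theorem,
\begin{equation}\label{eq:gir}
\rho(t,z)=e^{\zeta(t)\phi(t,z)}\gamma_t(z)\,\Ex\Bigl(\exp\Bigl(-\sum_{\eta_k\le t}d_k\phi(\eta_k,W_{\eta_k})\Bigr)\Bigm|W_t=z\Bigr).
\end{equation}
Since $\phi$ is convex in $z$, Pr\'ekopa's theorem shows that $\rho e^{-\zeta\phi}$ is log-concave. In other words,
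\[
\omega:=\zeta\chi-(\log\rho)_{zz}\ge0 .
\]

We also use the coordinates $(t,r)$, where $r=\phi_z(t,z)$, and put $U(t,r)=\Ex|\sm_t-r|$. In these coordinates
\begin{equation}\label{eq:rcoord}
U_t=\tfrac12\chi^2U_{rr}=\chi\rho=:j,\qquad\chi_t+\tfrac12\chi^2\chi_{rr}+\zeta\chi^2=0 .
\end{equation}
For $t\notin\{\eta_k\}$ define, with $\dot U$, $\dot\chi$ and $\chi_t$ taken at fixed $r$,
\[
\theta=\dot U/j,\qquad s=2\dot\chi/\chi,\qquad V=-2\chi_t/\chi=(\log\chi)_{zz}+2\zeta\chi .
\]
The expression $\Ex(\sigma-r)I_{\{Z_t>z\}}$ is maximal in $z$ when $\phi_z(t,z)=r$, and $\Ex\sigma$ does not depend on $\ve$. Hence
\begin{equation}\label{eq:Udot}
\dot U=2\,\partial_\ve\Ex(\sigma-r)I_{\{Z_t>z\}}\qquad(r,z\text{ fixed}).
\end{equation}

Call a function \emph{tame} if it and its derivatives are $O(e^{C|z|})$, uniformly for $t$ in compact subsets of $(0,\infty)$, with one-sided derivatives at the times $\eta_k$. The function $\phi$ is tame. So are $\rho/\gamma_t$ and its reciprocal, by \eqref{eq:gir}. So is $1/\chi$, because $\chi(t,Z_t)$ is a supermartingale, $Z$ has bounded drift, and $\chi(\eta_K,z)\ge ce^{-C|z|}$. If $F$ is tame and $\Ex F(W_t)=0$, then
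\begin{equation}\label{eq:stein}
\frac1{\gamma_t(z)}\int_z^\infty F\gamma_t=t\int_0^1\Ex F'\bigl(wz+\sqrt{t(1-w^2)}\,g\bigr)\,dw
\end{equation}
is tame. Together with \eqref{eq:Udot}, this shows that $\theta$ is tame. As $\rho$ has Gaussian tails, all integrations by parts below are justified.

\textbf{Step 2: a monotone quantity.} In the coordinates $(t,z)$ let
\[
\cA=\partial_t+\tfrac12\partial_z^2+(\zeta\phi_z+(\log\chi)_z)\partial_z,\qquad
\cB=\partial_t-\tfrac12\partial_z^2+(\zeta\phi_z-(\log\rho)_z)\partial_z .
\]
The generator of $(t,Z_t)$ sends $\chi F$ to $\chi(\cA F-\zeta\chi F)$. Therefore
\begin{equation}\label{eq:ibp}
\frac d{dt}\int jFH\,dz=\int j\,(H\cA F+F\cB H-\zeta\chi FH)\,dz .
\end{equation}
In the coordinates $(t,r)$ this generator is $\partial_t+\frac12\chi^2\partial_r^2$, and $(\partial_t-\frac12\chi^2\partial_r^2)(jF)=j(\cB F-VF)$. Differentiating \eqref{eq:rcoord} in $\ve$ and in $t$ thus gives
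\[
\cB\theta=s+V\theta,\qquad\cA s=(\zeta\chi-V)s,\qquad\cA V=(\zeta\chi-V)V .
\]
Directly from the definitions,
\[
(\cA\theta)_z=\cA\theta_z+(V-\zeta\chi)\theta_z,\qquad(\cB\theta)_z=\cB\theta_z+\omega\theta_z,\qquad j(\cA\theta-\cB\theta)=(j\theta_z)_z,
\]
and $\cB\theta^2=2\theta\cB\theta-\theta_z^2$. Hence \eqref{eq:ibp} yields
\begin{align*}
\frac d{dt}\int js\theta&=\int js^2,\\
\frac d{dt}\int jV\theta^2&=\int j\,(2V\theta\cB\theta-V^2\theta^2-V\theta_z^2),\\
\frac d{dt}\int j\theta_z^2&=\int j\,\bigl((\cB\theta)^2-(\cA\theta)^2-(V+\omega)\theta_z^2\bigr).
\end{align*}
So, between the times $\eta_k$, the function $\Lambda(t)=\int j(s\theta+V\theta^2-\theta_z^2)\,dz$ satisfies
\begin{equation}\label{eq:mono}
\Lambda'=\int j\bigl((\cA\theta)^2+\omega\theta_z^2\bigr)\,dz\ge0 .
\end{equation}

\textbf{Step 3: the jumps.} Differentiate $U$ and $\chi$ along $t=\eta_k+\ve\delta_k$ from both sides. This shows that $\theta$ and $s-\delta_kV$ are continuous at $\eta_k$. Since $V$ jumps by $2d_k\chi$, the jump of $\Lambda$ is $2d_k\int j\chi\theta(\theta+\delta_k)\,dz$. Moreover $\xi_k=(\Ex\sigma)^2+\int(U(\eta_k,r)-|r-\Ex\sigma|)\,dr$, so $\dot\xi_k=\int j\chi(\theta+\delta_k)\,dz$.

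\textbf{Step 4: the endpoints.} For $t<\eta_0$ we have $\rho=\gamma_t$. By \eqref{eq:Udot} and \eqref{eq:stein}, both $\theta$ and $\theta_z$ are then $O(te^{C|z|})$. Hence $\Lambda(0+)=0$.

For $t>\eta_K$ we have $\chi=\operatorname{Var}(\sigma|Z_t)$. As $\sigma$ takes finitely many values, $\Ex(|\sigma-\sm_t|\,|Z_t)$ is $O(\chi)$, and so is each conditional cumulant, of order at least two, of functions of $\sigma$. It follows that $s$ and $V$ are bounded for $t>\eta_K$.

Let $e_a(t,z)$ be $\partial_\ve\Pr(Z_t>z|\sigma=a)$ divided by the conditional density of $Z_t$ given $\sigma=a$. Put $e_t=e_\sigma(t,Z_t)$. By \eqref{eq:Udot}, $\chi\theta=2\Ex((\sigma-\sm_t)e_t|Z_t)$. Fix $T>\eta_K$. Given $\sigma$, the transitions after time $T$ do not depend on $\ve$, so $e_t=\Ex(e_T|Z_t,\sigma)$ for $t\ge T$. The functions $e_a(T,\cdot)$ are tame, and therefore $\sup_{t\ge T}\Ex e_t^4<\infty$. H\"older's inequality gives $|\chi\theta|\le C\chi^{3/4}\Ex(e_t^4|Z_t)^{1/4}$. Thus
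\[
\int j\theta^2\,dz\le C(\Ex\chi)^{1/2}(\Ex e_t^4)^{1/2}\to0\qquad(t\to\infty),
\]
because $\Ex\chi=\Ex(\sigma-\sm_t)^2\to0$. Hence $\limsup_{t\to\infty}\Lambda(t)\le0$.

By \eqref{eq:mono} and Step 4, the jumps of $\Lambda$ have a nonpositive sum. Therefore
\[
\sum_kd_k\delta_k\dot\xi_k=\sum_kd_k\int j\chi(\theta+\delta_k)^2-\sum_kd_k\int j\chi\theta(\theta+\delta_k)\ge0,
\]
where the $k$th integrals are taken at $t=\eta_k$. This is \eqref{eq:goal}.
\end{proof}

Let $u=\|\nu\|_2^2$. Since $0\le\Xi_\nu\le u$, inequality \eqref{eq:tangent} shows that $\Psi_\nu$ is Lipschitz in the $L_1$ distance. By rescaling and \eqref{eq:beta} we also get
\begin{equation}\label{eq:lip}
|\Phi_\nu(\eta)-\Phi_\nu(\eta')|\le\frac u2\int_0^\infty|\eta-\eta'|,\qquad\eta,\eta'\in\cP(v).
\end{equation}

\begin{lem}\label{lem:block}
Suppose that $\cS=\{x\in\er^L\colon\cL(x)=\nu\}$ is nonempty. There is $C=C(\nu,v)$ such that for all $\eta\in\cP_1(v)$,
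\[
0\le\Psi_\nu(\eta)-L^{-1}\Psi_\cS(\eta)\le CL^{-1/4},\qquad\|\Xi_\cS(\eta)-\Xi_\nu(\eta)\|_\infty\le CL^{-1/8}.
\]
\end{lem}

\begin{proof}
Consider a law $Q$ of $(Z^0,\dots,Z^K,\sigma)$ with $Z^0\sim\mathcal N(0,\eta_0)$ and $\sigma\in\mathsf A^L$. Let $D_k$ be the mean relative entropy of the conditional law of $Z^k$, given the past, with respect to $\mathcal N(Z^{k-1},\eta_k-\eta_{k-1})$. With $H$ denoting Shannon entropy, put
\[
J(Q)=\Ex\langle\sigma,Z^K\rangle+\tfrac12(v-\eta_K)\Ex|\sigma|^2+H(\sigma|Z^0,\dots,Z^K)-\sum_{k=1}^K\zeta_k^{-1}D_k .
\]
Apply the Gibbs variational principle at each level. It shows that $\Psi_\cS(\eta)=J(Q_\cS)$ is the maximum of $J$ over laws with $\sigma\in\cS$, and that $J(Q_\nu^{\otimes L})=L\Psi_\nu(\eta)$. It also expresses $L\Psi_\nu(\eta)-J(Q_\cS)$ as the sum of the conditional relative entropies of $Q_\cS$ with respect to $Q_\nu^{\otimes L}$, with weights $\zeta_k^{-1}\ge1$. Hence
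\begin{equation}\label{eq:KL}
0\le D(Q_\cS\|Q_\nu^{\otimes L})\le L\Psi_\nu(\eta)-\Psi_\cS(\eta).
\end{equation}

Under $Q_\nu^{\otimes L}$ the coordinates of $\sigma$ are iid with law $\nu$, and $\Ex|Z^K|^2\le CL$. We can move $\sigma$ into $\cS$ by changing $O(\sqrt L)$ coordinates on average. By the Cauchy--Schwarz and Fano inequalities, this lowers $J$ by at most $CL^{3/4}$. This proves the first estimate.

Now add to each of the two chains a second copy $\tilde\sigma$, conditionally independent of $\sigma$ given $Z^0,\dots,Z^k$. The relative entropy in \eqref{eq:KL} at most doubles. Under the product law, $\langle\sigma,\tilde\sigma\rangle$ is a sum of $L$ bounded independent variables. Hoeffding's lemma and the entropy inequality show that its two expectations differ by at most $C(L\cdot L^{3/4})^{1/2}$. This is the second estimate.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Symmetric entries}
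Let $2\le q\le p^*$, and let $\ve_j$ be independent signs. Interpolation gives $\|\sum\ve_jt_j\|_q\le\|t\|_{q^*}$. By Minkowski's inequality, $a_{p,q}=\|X_1\|_q$ for symmetric $X_1$. So, if also $p^*>2$, the norm in Theorem~\ref{thm:main} is asymptotically that of one column or one row.

\subsection{Chevet's bound}
Take the constant path $\xi\equiv u$ in \eqref{eq:Gamma}. By \eqref{eq:lip} the supremum is attained at $\eta\equiv v$. By Kantorovich duality $\Phi_\nu(v)=\sqrt v\max\Ex\sigma g$, where the maximum is over couplings of $\sigma\sim\nu$ with $g$. For $p^*,q<2$ we get
\[
\lambda_{p,q}\le\alpha^{1/q}\|g\|_q+\alpha^{1/q-1/2}\|g\|_{p^*}.
\]
This is the bound given by Chevet's inequality. The other paths $\xi$ provide the corrections to it.

\subsection{Failure of universality for $p=2$}
For Rademacher entries $\|X\|_{2\to1}\ge\|Xe_1\|_1=m$, so $\lambda_{2,1}\ge\alpha$. For Gaussian entries Chevet's inequality gives $\lambda_{2,1}\le\alpha\sqrt{2/\pi}+\sqrt\alpha$, which is smaller for large $\alpha$. Hence the sequence $t$ cannot be dropped from \eqref{eq:lambda}.

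\section{Gaussian matrices}\label{s:gauss}

Give each $j\le n$ a label $c_j$ from a fixed finite set. A \emph{labelled orbit} $\cX_n\subset\er^n$ is the orbit of one vector under the permutations that preserve labels. We say that it converges to $(\sigma,c)$ if all coordinates lie in a fixed finite set and the empirical law of $(x_j,c_j)_{j\le n}$ tends to the law of $(\sigma,c)$.

\begin{prop}\label{prop:gauss}
If labelled orbits $\cX_n\subset\er^n$ and $\cY_m\subset\er^m$ converge to $(\sigma,c)$ and $(\tau,d)$, then
\[
n^{-3/2}\,\Ex\max_{x\in\cX_n,\,y\in\cY_m}\langle Gx,y\rangle\to\Gamma(\sigma|c,\tau|d).
\]
\end{prop}

We first consider products of blocks. Let $\cS\subset\er^L$ and $\cT\subset\er^{L'}$ be finite sets, with $|x|^2=Lu>0$ on $\cS$ and $|y|^2=Lv>0$ on $\cT$. Put $n=NL$ and
\[
F_N=\Ex\log\sum_{x\in\cS^N,\,y\in\cT^N}e^{\langle Gx,y\rangle/\sqrt n},\qquad
P(\xi,\eta)=\Psi_\cS(\eta)+\Psi_\cT(\xi)-L\Theta(\xi,\eta).
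\]

\begin{lem}\label{lem:cavity}
With $\xi\in\cP_1(u)$ and $\eta\in\cP_1(v)$,
\[
\inf_\eta P(\Xi_\cS(\eta),\eta)\le\liminf_N\frac{F_N}N\le\limsup_N\frac{F_N}N\le\inf_\xi\sup_\eta P(\xi,\eta).
\]
\end{lem}

\subsection{Tools}
Gibbs averages are denoted by $\langle\cdot\rangle$. For replicas $(x^l,y^l)$ let $R_{l,l'}=\langle x^l,x^{l'}\rangle/n$ and $R'_{l,l'}=\langle y^l,y^{l'}\rangle/n$. Let $(w_\gamma)_{\gamma\in\mathbb N^K}$ be the Ruelle cascade with parameters $\zeta_1<\dots<\zeta_K$. Two samples from it have their last common ancestor at depth $\gamma\wedge\gamma'=k$ with probability $\zeta_{k+1}-\zeta_k$. The \emph{array of} $\eta\in\cP_1(v)$ has entries $\eta_{\gamma^l\wedge\gamma^{l'}}$ off the diagonal and $v$ on it. We use the following standard facts from \cite[Chapters 1--4]{Pan}. They require only that $|y|$ be constant.

\begin{enumerate}
\item[(T1)] Add to the Hamiltonian an independent Gaussian process $g_N(y)$ with covariance $N^{2/3}\sum_{k\ge1}4^{-k}\varsigma_k^2(R'/v)^k$, where $\varsigma_k\in[1,2]$. This changes the free energy by $o(N)$. Suppose that the log-partition function has fluctuations $O(\sqrt N)$. Then the errors in the Ghirlanda--Guerra identities for $R'$, averaged over independent uniform $\varsigma_k$, tend to zero. The assumption holds for Gaussian Hamiltonians of variance $O(N)$, also in the presence of a fixed cascade.
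\item[(T2)] A limiting array $R'$ satisfying these identities has entries in $[0,v]$. It is the limit in law of the arrays of any paths $\eta^i\in\cP_1(v)$ that converge in $L_1[0,1]$ to the quantile function of $R'_{1,2}$.
\item[(T3)] Let $z(y)\in\er^L$ be an independent Gaussian field with covariance $R'\,\mathrm{Id}$. The quantity $\Ex\log\langle\sum_{x\in\cS}e^{\langle x,z(y)\rangle}\rangle$ is continuous in the law of the array $R'$. So are the averages of continuous functions of finitely many overlaps and new spins $x$ under the measure tilted by $e^{\langle x,z(y)\rangle}$. The same holds for several independent fields and a joint array $(R,R')$.
\item[(T4)] For cascades these logarithmic functionals are computed by \eqref{eq:rec}. Reweighting a cascade by a function of iid marks on its vertices preserves the law of $(\gamma^l\wedge\gamma^{l'})$. Given this tree, the new spins in (T3) are generated by the chain $Q_\cS$ branching along the tree, independently for different blocks.
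\end{enumerate}

\subsection{Upper bound in Lemma~\ref{lem:cavity}}
Fix $\xi$ and the cascade with its levels. Let $Y(\gamma)\in\er^{NL'}$ be Gaussian with covariance $\xi_{\gamma\wedge\gamma'}\mathrm{Id}$. For $t\in[0,1]$ let $\Pi$ be Poisson with mean $tN$, and put
\[
F(t)=\Ex\log\sum_\gamma w_\gamma\sum_{x\in\cS^\Pi,\,y\in\cT^N}\exp\Bigl(\frac{\langle Gx,y\rangle}{\sqrt n}+\sqrt{1-t}\,\langle Y(\gamma),y\rangle+g_N(y)\Bigr)+\frac{1-t}2(u-\xi_K)nv,
\]
where $\Ex$ includes the average over $\varsigma$. Then $F(0)=N\Psi_\cT(\xi)+o(N)$. One block of $x$ changes the free energy by $O(1)$, so $F(1)=F_N+o(N)$. Differentiating the Poisson law and integrating by parts, we get
\[
\frac{F'(t)}N=\Ex\log\Bigl\langle\sum_{x\in\cS}e^{\langle x,z(y)\rangle}\Bigr\rangle-\frac L2\bigl(uv-\Ex\langle\xi_{\gamma^1\wedge\gamma^2}R'_{1,2}\rangle\bigr).
\]

Condition on $\Pi$ and $\varsigma$. By (T4), $\xi_{\gamma^1\wedge\gamma^2}$ has quantile function $\xi$. The rearrangement inequality bounds $\Ex\langle\xi_{\gamma^1\wedge\gamma^2}R'_{1,2}\rangle$ by the integral of $\xi$ against the quantile function of $R'_{1,2}$. Consider any sequence of values of $(N,t,\Pi,\varsigma)$ along which the Ghirlanda--Guerra errors vanish. By (T2)--(T4) and compactness, the upper limit of the conditional right-hand side is at most
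\[
\sup_\eta\{\Psi_\cS(\eta)-L\Theta(\xi,\eta)\}.
\]
The right-hand side is bounded, and by (T1) the errors tend to zero in probability for each $t$. Integration over $t$ gives the upper bound. \qed

\subsection{Lower bound in Lemma~\ref{lem:cavity}}
We follow the scheme of \cite{ASS}. Let $\Delta_N(\varsigma)$ be the difference between the perturbed free energies of sizes $N+1$ and $N$. Let $\langle\cdot\rangle_k$ be the Gibbs average on $\cS^{N-k}\times\cT^N$ for the Hamiltonian $\langle Gx,y\rangle/\sqrt{n+L}+g_N(y)$. The covariances of $g_N$ and $g_{N+1}$ differ by $o(1)$. Separating the last blocks of $x$ and $y$ therefore gives
\begin{equation}\label{eq:ASS}
\Delta_N=\Ex\log\Bigl\langle\sum_{\bar x\in\cS,\,\bar y\in\cT}e^{\langle\bar x,z(y)\rangle+\langle\bar y,z'(x)\rangle}\Bigr\rangle_0-\Ex\log\langle e^{Y(x,y)}\rangle_0+o(1).
\end{equation}
Here $z,z',Y$ are independent Gaussian fields with covariances $R'\,\mathrm{Id}$, $R\,\mathrm{Id}$ and $LRR'$.

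The differences $\Delta_N$ are bounded. By (T1) and a diagonal argument we can choose a subsequence and parameters $\varsigma=\varsigma(N)$ with three properties:
\begin{itemize}
\item $\lim\Delta_N\le\liminf F_N/N$;
\item the joint array $(R,R')$ converges in law under $\Ex\langle\cdot\rangle_0$;
\item for each $k\ge0$, the array $R'$ converges under $\Ex\langle\cdot\rangle_k$ to an array satisfying the Ghirlanda--Guerra identities.
\end{itemize}
We pass from $\langle\cdot\rangle_k$ to $\langle\cdot\rangle_0$ by a tilt as in (T3). So, by (T2)--(T4), the limit law of $R'$ does not depend on $k$. Let $\eta^i$ be paths approximating it, and put $\xi^i=\Xi_\cS(\eta^i)$.

Take pairs $l_e\ne l'_e$, $e\le k$, and a continuous function $f$ of finitely many entries of $R'$. The blocks $x_1,\dots,x_N$ of $x$ are exchangeable, so
\[
\Ex\Bigl\langle f\prod_{e\le k}R_{l_e,l'_e}\Bigr\rangle_0=\Ex\Bigl\langle f\prod_{e\le k}L^{-1}\langle x_e^{l_e},x_e^{l'_e}\rangle\Bigr\rangle_0+O(1/N).
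\]
View these $k$ blocks as new spins added to $\langle\cdot\rangle_k$. By (T3) and (T4), the limit of this expression is the limit, as $i\to\infty$, of the mean of $f\prod_e\xi^i_{\gamma^{l_e}\wedge\gamma^{l'_e}}$ for the array of $\eta^i$. Thus the limit law of $(R,R')$ is the limit of the joint arrays of $(\xi^i,\eta^i)$ on a common cascade.

For these arrays the two expectations in \eqref{eq:ASS} equal $\Psi_\cS(\eta^i)+\Psi_\cT(\xi^i)$ and $L\Theta(\xi^i,\eta^i)$. By (T3), $\lim\Delta_N=\lim_iP(\xi^i,\eta^i)$, which proves the lower bound. \qed

\subsection{Proof of Proposition~\ref{prop:gauss}}
The case $uv=0$ is trivial. Define $\Gamma^\beta$ by \eqref{eq:Gamma} with $\Phi^\beta$ and $\cP_\beta$ in place of $\Phi$ and $\cP$. We claim that
\begin{equation}\label{eq:free}
\frac1{\beta n}\Ex\log\sum_{x\in\cX_n,\,y\in\cY_m}e^{\beta\langle Gx,y\rangle/\sqrt n}\to\Gamma^\beta .
\end{equation}

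By scaling we may take $\beta=1$. Changing, adding or deleting $\delta n$ coordinates alters the left-hand side by $O(\sqrt\delta)$, because $\Ex\|G\|_{2\to2}\le\sqrt m+\sqrt n$. The number $\Gamma^1$ is continuous in $\alpha$ and in the positive weights of the laws of $(\sigma,c)$ and $(\tau,d)$. Indeed, the optimal $b$ is locally bounded, and $\Psi_\nu(\eta)-uv/2$ is a Lipschitz function of $\eta|_{[0,1)}$. So we may assume that $\alpha$ and all the weights are rational. We may also assume that $n=NL$, $m=\alpha n$, and that these weights are realized exactly by labelled orbits $\cS\subset\er^L$ and $\cT\subset\er^{\alpha L}$, with $\cS^N\subset\cX_n$ and $\cT^N\subset\cY_m$.

Counting gives $|\cX_n|\le(L+1)^{CN}|\cS^N|$. Choosing label-preserving permutations at random, we cover $\cX_n$ by $Cn(L+1)^{CN}$ copies of $\cS^N$, and we do the same for $\cY_m$. All pairs of copies have equally distributed partition functions. By Gaussian concentration, the left-hand side of \eqref{eq:free} differs from $F_N/n$ by at most $C\sqrt{\log L/L}+o(1)$.

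The sets $\cS$ and $\cT$ are products, over the labels, of sets as in Lemma~\ref{lem:block}, and the recursion is additive on products. So the upper bound of Lemma~\ref{lem:cavity}, divided by $L$, is at most $\Gamma^1$. For the lower bound fix $\eta$ and let $\xi=\sum_i\Pr(c=i)\Xi_{\mathrm{Law}(\sigma|c=i)}(\eta)$. By Lemma~\ref{lem:block} and the Lipschitz property,
\[
L^{-1}P(\Xi_\cS(\eta),\eta)\ge\Psi_{\sigma|c}(\eta)+\alpha\Psi_{\tau|d}(\xi)-\Theta(\xi,\eta)-CL^{-1/8}.
\]
By \eqref{eq:tangent}, $\eta$ maximizes $\Psi_{\sigma|c}-\Theta(\xi,\cdot)$. Hence the right-hand side is at least $\Gamma^1-CL^{-1/8}$. Letting $L\to\infty$ we obtain \eqref{eq:free}.

It remains to let $\beta\to\infty$. The left-hand side of \eqref{eq:free} is within $C/\beta$ of the normalized expected maximum. By \eqref{eq:beta}, replacing $\Phi^\beta$ by $\Phi$ also costs at most $C/\beta$. Let $\xi\in\cP_\beta(u)$ and $\eta\in\cP(v)$, and raise $\eta$ to $v$ on $[\beta,\infty)$. Then $\Theta$ decreases by $\frac u2\int_\beta^\infty(v-\eta)$, and by \eqref{eq:lip} $\Phi_{\sigma|c}$ decreases by no more. So the suprema over $\cP_\beta(v)$ and over $\cP(v)$ agree. The sets $\cP_\beta(u)$ increase to $\cP(u)$, hence $\Gamma^\beta\to\Gamma$. \qed

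\subsection{External fields}
Let $\nu$ and $\mu$ be empirical laws of $n$ and $m$ points. Let $h_j$ and $h_i'$ be independent copies of $h$ and $h'$, independent of $G$. Put
\[
\cG^{(n)}(\nu,\mu;h,h')=\frac1n\Ex\max_{\cL(x)=\nu,\ \cL(y)=\mu}\Bigl(\frac{\langle Gx,y\rangle}{\sqrt n}+\sum_jh_jx_j+\sum_ih_i'y_i\Bigr).
\]

\begin{prop}\label{prop:fields}
On sets with bounded second moments, $\cG$ is Lipschitz in the laws $\nu$, $\mu$, $\mathrm{Law}(h)$, $\mathrm{Law}(h')$ with respect to the Wasserstein distance $W_2$. Moreover, $\cG^{(n)}-\cG\to0$ uniformly on $W_2$-compact sets.
\end{prop}

\begin{proof}
By the Cauchy--Schwarz inequality, the functions $\cG^{(n)}$ are Lipschitz on such sets, with constants independent of $n$. It therefore suffices to prove $\cG^{(n)}(\nu_n,\mu_n;h,h')\to\cG(\nu,\mu;h,h')$ for $\nu_n\to\nu$ and $\mu_n\to\mu$ supported in a fixed finite set.

For the upper bound choose simple functions $c(h)$ and $d(h')$ within $\ve$ of $h$ and $h'$ in $L_2$. Replace the fields by them, at a cost $O(\ve)$, and use their values as labels. Given the labels, the maximum splits over polynomially many pairs of labelled orbits, and the field terms are constant on each pair. By Gaussian concentration we may exchange the expectation with the maximum over these pairs. By compactness and Proposition~\ref{prop:gauss}, the upper limit is at most
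\[
\sup\{\Ex\sigma c+\alpha\Ex\tau d+\Gamma(\sigma|c,\tau|d)\}+O(\ve)\le\cG+O(\ve).
\]

For the lower bound fix admissible $(\sigma,c)$ and $(\tau,d)$, and label the coordinates by $c(h_j)$ and $d(h_i')$. Choose $x,y$ maximizing $\langle Gx,y\rangle$ over labelled orbits that converge to these pairs. The choice depends only on $G$ and the labels. Hence $\Ex h_jx_j=\Ex[\Ex(h_j|c(h_j))x_j]$, and likewise for $y$. The normalized field terms thus have means tending to $\Ex\sigma h$ and $\alpha\Ex\tau h'$. Proposition~\ref{prop:gauss} handles the remaining term.
\end{proof}

\section{Reduction to bounded entries}\label{s:trunc}

We use the following bound of Bandeira and van Handel \cite{BvH}. If $Y$ has iid symmetric entries, then
\begin{equation}\label{eq:BvH}
\Ex\|Y\|_{2\to2}\le C\bigl(\sqrt{m+n}\,\|Y_{1,1}\|_2+\sqrt{\log(m+n)}\,\|Y_{1,1}\|_\infty\bigr).
\end{equation}

\begin{lem}\label{lem:tail}
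Assume condition {\rm(a)} of Theorem~\ref{thm:main}. Let $Y^D=(\ve_{i,j}X_{i,j}I_{\{|X_{i,j}|>D\}})$, where $\ve_{i,j}$ are independent signs. Then
\[
\lim_{D\to\infty}\limsup_nn^{-\kappa}\Ex\|Y^D\|_{p\to q}=0 .
\]
\end{lem}

\begin{proof}
By duality we may assume $q\le p^*$. If $q\le2$ we increase $p$ to $p\vee2$, and if $q>2$ we increase it to $q^*$. This keeps $\kappa$ and does not decrease the norm. Put $s_D=\|Y^D_{1,1}\|_2$, so that $s_D\to0$.

\textbf{Case 1}, when $\kappa\ge1$. Then $q\le2\le p$ and $1/q-1/p\ge1/2$. Let $Y_i$ be the rows of $Y^D$. Symmetrization and the contraction principle give
\[
\Ex\|Y^D\|_{2\to1}=\Ex\sup_{|x|\le1}\sum_i|\langle Y_i,x\rangle|\le ms_D+4\Ex\Bigl|\sum_i\ve_iY_i\Bigr|\le Cns_D .
\]
By duality the same bound holds for $\|Y^D\|_{\infty\to2}$. By the Riesz--Thorin theorem it holds for $\|Y^D\|_{p\to q_0}$, where $1/q_0=1/p+1/2$. Multiplying by $m^{1/q-1/q_0}$, we get $\Ex\|Y^D\|_{p\to q}\le Cn^\kappa s_D$.

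\textbf{Case 2}, when $\kappa<1$. Put $a=2/\kappa>2$ and $T=n^{\kappa\wedge1/2}/\log n$. Write $Y^D=Y'+Y''+Y'''$, according to whether the modulus of an entry lies in $(D,T]$, in $(T,n^\kappa]$, or above $n^\kappa$. By (a),
\[
\Ex\sum_{i,j}|Y'''_{i,j}|=o(n^{2+\kappa(1-a)})=o(n^\kappa).
\]

Let $\Delta$ be the largest number of nonzero entries in a row or column of $Y''$. Since $n\Pr(|X_1|>T)\le n^{-c}$ for large $n$, a union bound gives $\Ex\Delta^2\le C$. By K\H{o}nig's theorem, $Y''$ splits into $\Delta$ matrices with at most one nonzero entry in each row and column. The norm of such a matrix is the $\ell_r$-norm of its entries, where $1/r=(1/q-1/p)_+$. We have $r>a$, because $\kappa<1$. Fix $r'\in(a,r)$. By (a),
\[
\Ex\sum_{i,j}|Y''_{i,j}|^{r'}=o(n^{2+\kappa(r'-a)})=o(n^{\kappa r'}).
\]
The Cauchy--Schwarz inequality now gives $\Ex\|Y''\|_{p\to q}=o(n^\kappa)$.

If $q\le2\le p$, then \eqref{eq:BvH} yields
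\[
\Ex\|Y'\|_{p\to q}\le Cn^{\kappa-1/2}\Ex\|Y'\|_{2\to2}\le Cn^\kappa(s_D+o(1)).
\]
If $p^*=q>2$, split $Y'$ into layers $Y_w$ with moduli in $(w,2w]$, where $w=D,2D,4D,\dots$. We have $\Pr(|X_1|>w)\le Cw^{-2q}$. Interpolating between \eqref{eq:BvH} and $\|Y_w\|_{1\to\infty}\le2w$, we obtain
\[
\Ex\|Y_w\|_{q^*\to q}\le Cw\bigl(nw^{-2q}+\log n\bigr)^{1/q}\le C\bigl(n^{1/q}/w+w\log^{1/q}n\bigr).
\]
The sum over $w\le T$ is at most $Cn^{1/q}(1/D+o(1))$.
\end{proof}

Let $\tilde X_1$ be $X_1I_{\{|X_1|\le D\}}$, centered and normalized to variance one, and let $\tilde X$ be the corresponding matrix. Under (a), symmetrization and Lemma~\ref{lem:tail} show that $\|X-\varrho_D\tilde X\|_{p\to q}$ is negligible in $L_1$ on the scale $n^\kappa$, as first $n$ and then $D$ tend to infinity. Here $\varrho_D\to1$ is the standard deviation of the truncated variable.

The limiting quantities are stable too. By Proposition~\ref{prop:fields}, passing from $X_1$ to $\tilde X_1$ changes \eqref{eq:lambda} and $\cG_M$ by $O(\|X_1-\tilde X_1\|_2)$, uniformly in $M$. If $p^*>2$ and $q\le p^*$, then (a) gives $X_1\in L_{q\vee2}$. By the Marcinkiewicz--Zygmund inequality, $a_{p,q}$ is then finite and changes by $O(\|X_1-\tilde X_1\|_{q\vee2})$. The case $q>p^*$, $q>2$ is dual. It is therefore enough to prove (c) and Theorem~\ref{thm:chevet} for bounded entries.

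For entries bounded by $D$ we use Talagrand's inequality \cite{Tal} in the following form. If $f_1,\dots,f_k$ are convex functions of the entries, $1$-Lipschitz for the Euclidean norm, then
\begin{equation}\label{eq:Tal}
\Ex\max_i|f_i-\Ex f_i|\le CD\sqrt{\log2k}.
\end{equation}

\section{Permutation invariant sets}\label{s:perm}

\begin{proof}[Proof of Theorem~\ref{thm:chevet}]
Let $|X_1|\le D$ and put $\ve_M=\sqrt{\log(eM)}/M$. Constants may depend on $D$ and $\alpha$. The supports $J$ of $x'$ and $I$ of $y'$ satisfy $|J|\le n/M^2$ and $|I|\le m/M^2$. For $\nu=\cL(x'')$ and $\mu=\cL(y'')$ put
\[
W=W(J,x',\nu;I,y',\mu)=n^{-3/2}\max_{\bar x,\bar y}\langle X(x'+\bar x),y'+\bar y\rangle .
\]
Here $\bar x$ vanishes on $J$ and has empirical law $\nu$, while $\bar y$ vanishes on $I$ and has empirical law $\mu$. The maximum in the theorem is the maximum of $W$ over all rearrangements of $x'$ and $y'$. The mean $\Ex W$ is the same for all of them.

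\textbf{Step 1: uniform concentration.} For each $J$ and $I$, approximate $x'$ and $y'$ by points of $\sqrt n/M$-nets. Round the atoms of $\nu$ and $\mu$ towards zero to multiples of $1/M$. This changes $W$ by at most $C\|X\|_{2\to2}/(M\sqrt n)$, and it leaves at most $\exp(C\ve_M^2n+o(n))$ values of the parameters. Each $W$ is convex in $X$ and $Cn^{-1/2}$-Lipschitz. By \eqref{eq:Tal},
\[
\Ex\sup|W-\Ex W|\le C\ve_M+o(1).
\]
It remains to compare $\Ex W$ with $\cG_M(x,y)$, uniformly in $x$ and $y$.

\textbf{Step 2: decoupling.} The term $n^{-3/2}\langle Xx',y'\rangle$ has $L_2$-norm $O(n^{-1/2})$, so we drop it. The other three terms involve disjoint blocks of $X$. Take independent copies $X^1,X^2,X^3$ of $X$ and put
\[
W'=n^{-3/2}\max_{\cL(\bar x)=\nu,\ \cL(\bar y)=\mu}\bigl(\langle X^1\bar x,\bar y\rangle+\langle X^2\bar x,y'\rangle+\langle X^3x',\bar y\rangle\bigr).
\]
Each $\bar x$ has at least $|J|$ zeros, and each $\bar y$ has at least $|I|$ zeros. Prescribing the positions of these zeros, we write $W'$ as a maximum of $\binom n{|J|}\binom m{|I|}\le\exp(C\ve_M^2n)$ variables. Each of them is distributed as $W$ without the dropped term. So \eqref{eq:Tal} gives $|\Ex W'-\Ex W|\le C\ve_M+o(1)$.

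\textbf{Step 3: passing to a Gaussian matrix.} Condition on $X^2$ and $X^3$. Replace the maximum in $W'$ by $(\beta n)^{-1}\log\sum\exp(\beta n\,\cdot)$. This costs $O(\beta^{-1}\log n)$. The coordinates of $\bar x$ and $\bar y$ are bounded by $M$, so the third derivative of the new function in any entry of $X^1$ is $O(\beta^2M^6n^{-5/2})$. Lindeberg's method replaces $X^1$ by $G$ at a cost $O(\beta^2M^6n^{-1/2})$. With $\beta=n^{1/8}$ we get
\[
\Ex W'=\cG^{(n)}(\nu,\mu;h,h')+o(1),\qquad h=n^{-1/2}\sum_iy_i'X_i,\quad h'=n^{-1/2}\sum_jx_j'X_j .
\]
The laws $\nu$ and $\mu$ are supported in $[-M,M]$, and $h,h'$ have uniformly bounded fourth moments. So all four laws stay in a $W_2$-compact set, and Proposition~\ref{prop:fields} gives $\Ex W'=\cG_M(x,y)+o(1)$ uniformly. Since $\ve_M\to0$, the theorem follows.
\end{proof}

\section{Operator norms}\label{s:norms}

In Theorem~\ref{thm:main}, (c) clearly implies (b). Suppose that (b) holds with limit $\lambda$. Since $\|X\|_{p\to q}\ge\max|X_{i,j}|$, we get $mn\Pr(|X_1|>(\lambda+1)n^\kappa)\to0$, which gives (a). By Section~\ref{s:trunc}, it remains to prove (c) for bounded entries.

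\subsection{Case $p^*,q\le2$}
Here $\kappa=3/2-1/p-1/q^*$, so
\[
n^{-\kappa}\|X\|_{p\to q}=(m/n)^{-1/q^*}n^{-3/2}\sup\{\langle Xx,y\rangle\colon x\in n^{1/p}B_p^n,\ y\in m^{1/q^*}B_{q^*}^m\}.
\]
These two balls are permutation invariant and lie in $\sqrt nB_2^n$ and $\sqrt mB_2^m$. By Theorem~\ref{thm:chevet} we only have to find the supremum of $\cG_M$ over them.

If $p>2$, then $\|\cL(x'')\|_p\le1$ and $|x'|^2\le nM^{2-p}$. By Proposition~\ref{prop:fields}, the field created by $x'$ may be dropped as $M\to\infty$. If $p=2$, then $t=x'/\sqrt n$ satisfies $\|\cL(x'')\|_2^2+|t|^2\le1$. The same applies to $y$, with $s=y'/\sqrt m$. This proves the upper bound in \eqref{eq:lambda}.

Conversely, take admissible $(\nu,t,\mu,s)$ and multiply them by $1-\ve$. Let $x=(\sqrt n\,t,\bar x)$ and $y=(\sqrt m\,s,\bar y)$, where $\bar x,\bar y$ take values in the supports of $\nu,\mu$, and $\cL(\bar x)\to\nu$, $\cL(\bar y)\to\mu$. For large $n$ these vectors lie in the two balls. If $M$ exceeds the moduli of all atoms of $\nu$ and $\mu$, then $\cG_M(x,y)$ tends to the corresponding term of \eqref{eq:lambda}. Letting $\ve\to0$ gives the lower bound.

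\subsection{Case $2<p^*,q<\infty$}
We prove Theorem~\ref{thm:shapes}, which contains (c) in this range. We split vectors into large and small coordinates, as is done in \cite{CS,LS}.

Put $N=m\vee n$ and $\gamma=1/(p^*\vee q)$. Since $A\ge m^{1/q}$ and $B\ge n^{1/p^*}$, we have $A\vee B\ge N^\gamma$. Let $\theta=\gamma/6$ and $0<\theta'<\theta\min\{1-p/2,1-q^*/2\}$. Truncate the entries at $N^{\theta'}$ and center them, obtaining a matrix $\hat X$. All moments of $X_1$ are finite. So the change of each entry is, in every $L_r$ with $r<\infty$, smaller than any power of $1/N$. It therefore suffices to bound $\|\hat X\|_{p\to q}$ from above, and $\Ex\|\hat Xt\|_q\le(1+o(1))A$ for $t\in B_p^n$.

Call a vector sparse if it has at most $N^{2\theta}$ nonzero coordinates. Choose an $N^{-1}$-net of the $\ell_p$-ball in each coordinate subspace of that dimension. Together these nets have at most $\exp(CN^{2\theta}\log N)$ points. For $t\in B_p^n$ the function $\|\hat Xt\|_q$ is convex and $1$-Lipschitz in $\hat X$. By \eqref{eq:Tal}, applied also to the transpose, all sparse $t$ and $s$ satisfy
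\begin{equation}\label{eq:sparse}
\|\hat Xt\|_q\le(A+E)\|t\|_p,\qquad\|\hat X^Ts\|_{p^*}\le(B+E)\|s\|_{q^*}.
\end{equation}
Here $E\ge0$ is a random variable with $\Ex E\le o(A\vee B)+CN^{\theta+\theta'}\sqrt{\log N}=o(A\vee B)$.

Split $t\in B_p^n$ as $t'+t''$, where $t'$ keeps the coordinates of modulus larger than $N^{-\theta}$. Split $s\in B_{q^*}^m$ in the same way. Then $t'$ and $s'$ are sparse, $|t''|\le N^{-\theta(1-p/2)}$, and $|s''|\le N^{-\theta(1-q^*/2)}$. We have
\[
|\langle\hat Xt',s'\rangle|\le2N^{\theta'+4\theta}=o(N^\gamma).
\]
Symmetrization, the contraction principle and Chevet's inequality give
\[
\Ex\sup\langle\hat Xt'',s''\rangle\le C_{p,q}N^{\theta'}\bigl(n^{1/p^*}\sup|s''|+m^{1/q}\sup|t''|\bigr)=o(A\vee B).
\]
By \eqref{eq:sparse}, the two mixed terms add up to at most
\[
(A\vee B+E)\bigl(\|s''\|_{q^*}\|t'\|_p+\|s'\|_{q^*}\|t''\|_p\bigr)\le A\vee B+E .
\]
The last step uses the Cauchy--Schwarz inequality and $p,q^*\le2$. Hence $\Ex(\|X\|_{p\to q}-A\vee B)_+=o(A\vee B)$.

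For the lower bound we may, by duality, pass to a subsequence on which $A\ge B$. Then $m\to\infty$. Let $t$ attain the supremum in $A$. The variable $\|Xt\|_q^q$ has mean $A^q$ and variance $O(m)$, so $\|Xt\|_q/A\to1$ in $L_1$. This proves Theorem~\ref{thm:shapes}.

\subsection{Remaining cases}
By duality we are left with $q\le2<p^*$, and with $p=1$, $q<\infty$. In both cases the law of large numbers for $\|Xt\|_q^q$, with $t$ fixed, gives the lower bound $\alpha^{1/q}a_{p,q}$.

If $p=1$, the norm is the largest $\ell_q$-norm of a column. By \eqref{eq:Tal} it is at most $m^{1/q}\|X_1\|_q$, up to an error $O(m^{(1/q-1/2)_+}\sqrt{\log n})$ in $L_1$. This is the upper bound.

If $q\le2<p^*$, split $t=t'+t''$ as above with $\theta=1/10$. The function $\|Xt'\|_q$ is now $m^{1/q-1/2}$-Lipschitz. The argument for \eqref{eq:sparse} gives $\sup\|Xt'\|_q\le m^{1/q}a_{p,q}+E$, where $\Ex E=o(m^{1/q})$. Finally,
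\[
\Ex\sup\|Xt''\|_q\le m^{1/q-1/2}N^{-\theta(1-p/2)}\,\Ex\|X\|_{2\to2}=o(m^{1/q}).
\]
This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
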